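\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}
\numberwithin{equation}{section}
\swapnumbers

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newcommand{\PartName}{}
\newtheorem{Part}[equation]{\PartName}
\newenvironment{topic}[1]{\renewcommand{\PartName}{#1}\begin{Part}}{\end{Part}}
\theoremstyle{remark}
\newtheorem*{org}{Organization of the paper}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathbf V}
\newcommand{\Op}{\mathbf{Op}}
\newcommand{\tor}{^{\mathrm{tor}}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
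\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\holim}{holim}

\begin{document}
\title[The four-disc]{The four-disc and automorphisms of operads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the embedding calculus approximation to the diffeomorphism
group of the $4$-disc has homotopy groups of uncountable rank in
infinitely many degrees. The calculus therefore does not converge for the
$4$-disc, the one disc left undecided by the work of Krannich and Kupers.
\end{abstract}
\maketitle

\section{Introduction}

A diffeomorphism of a compact smooth manifold $M$ acts on the spaces of
configurations of small discs in $M$, compatibly with deleting and splitting
discs. The \emph{embedding calculus} of Goodwillie and Weiss \cite{We}
\cite{GW} retains only this action, and so gives a map
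\begin{equation}\label{approx}
\Diff_\partial(M)\to T_\infty\Diff_\partial(M).
\end{equation}
The calculus \emph{converges} if this is a weak equivalence. The homotopy
fibre of \eqref{approx} is the loop space of the Disc-structure space of
Krannich and Kupers \cite{KKdisc}. They prove that the structure space of
$D^d$ is contractible for $d\le2$ \cite{KKsurf}, and that it is not
contractible for $d=3$ or $d\ge5$ \cite{KKdisc}. Their examples in dimension
four come from exotic smooth structures \cite{KnK} and do not include the
disc. This case has a special interest. The homotopy classes in
$\Diff_\partial(D^4)$ found by Watanabe \cite{Wat} are detected by
configuration spaces, and one might hope that configuration spaces
determine the whole homotopy type. We prove that \eqref{approx} does not do
this.

\begin{thm}\label{main} (\S\ref{final})
Let $M$ be $D^4$, $S^4$, or any nonempty compact $4$-dimensional submanifold
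of $\R^4$. For every $k\ge0$, at least one of the groups
\[
\pi_{4k+1}T_\infty\Diff_\partial(M),\qquad
\pi_{4k+5}T_\infty\Diff_\partial(M)
\]
has uncountable rank. In particular \eqref{approx} is not a weak
equivalence, and it does not become a rational equivalence after any number
of loopings.
\end{thm}

It follows that the structure space of $D^d$ is contractible exactly when
$d\le2$.

Our starting point is the discovery of Dwyer and Hess \cite{DH}, and
independently of Turchin \cite{Tu}, that the limit of the calculus for long
knots is a double loop space of a space of operad maps. Ducoulombier and
Turchin \cite{DT} extended the bimodule argument behind this to higher
dimensions; other proofs are in \cite{BW} and \cite[\S5.9]{KKop}. In
codimension zero the result is a fibration sequence
\begin{equation}\label{deloop}
\Omega^{d+1}\Aut(E_d)\to T_\infty\Diff_\partial(D^d)\to\Omega^dO(d),
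\end{equation}
where $E_d$ is the little $d$-disc operad. No smoothing theory for manifolds
is involved, and $d=4$ is allowed. The substance of \ref{main} is thus the
following statement, in degrees high enough to survive $\Omega^5$.

\begin{thm}\label{operadic} (\S\ref{truncations})
For every odd $m\ge1$, at least one of the groups $\pi_{2m}\Aut(E_4)$ and
$\pi_{2m+4}\Aut(E_4)$ has uncountable rank.
\end{thm}

This also answers a question of Kupers \cite[4.7]{Ku} in dimension four. By
contrast, the automorphism space of the rationalization of $E_4$ has
finite-dimensional homotopy groups in positive degrees \cite{FW}.

\begin{topic}{More details}\label{details}
An \emph{operad} is a symmetric $\infty$-operad \cite{HA}, and $\Op$ is the
$\infty$-category of these. Mapping spaces are derived, and actions and
diagrams are homotopy coherent. An operad $O$ is \emph{reduced} if it has
one colour and $O(0)$ and $O(1)$ are contractible. Inputs can then be
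forgotten, so that $I\mapsto O(I)$ is contravariant for injections of finite
sets. The Boardman--Vogt tensor product $\otimes$ preserves colimits in each
variable, and the product of cubes gives an equivalence
$E_2\otimes E_2\to E_4$ \cite[2.2.5, 5.1.2.2]{HA}.

Throughout, $m$ is a positive odd integer, $p>2m+3$ is a prime, and $q$ is a
positive integer which is a primitive root mod $p$. We write $\cE$ for the
arity-wise $p$-completion of $E_4$ and $\cM=B\Aut(\cE)$ for its moduli space.
Let $G=\Gal(\bar\Q/\Q)$, let $\chi:G\to\Z_p^\times$ be the cyclotomic
character, and let $G^1=\ker\chi$. Fix $g\in G$ with $\chi(g)=q$.

Put $\zeta=e^{2\pi i/p}$. For $1\le a\le p-1$ consider the cyclotomic unit
\[
\eta_a=(\zeta^{aq}-1)/(\zeta^a-1).
\]
Define homomorphisms $k_a,\kappa:G^1\to\Z/p$ by
\[
\sigma(\eta_a^{1/p})=\zeta^{k_a(\sigma)}\eta_a^{1/p},\qquad
\kappa=\sum_{a=1}^{p-1}a^{p-2-m}k_a .
\]
\end{topic}

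\begin{topic}{Method of proof}
We use the part of the delooping \eqref{deloop} which looping throws away.
The symmetries we start from lie in $\pi_0$ and $\pi_1$ of $\Aut(\cE)$, and
the classes of high degree arise from the way in which they commute.

The completion of $E_2$ has an action of $\cG=B\Z_p\rtimes G$, in which
$B\Z_p$ is the completed group of rotations and $G$ acts on it through
$\chi$. From $E_2\otimes E_2\simeq E_4$ we get an action of $\cG\times\cG$ on
$\cE$ (\ref{action}). Let $Y=K(\Z_p^2,2)$ be the universal cover of
$B\cG\times B\cG$, and $\xi:Y\to\cM$ the resulting map. The copy of $G^1$ in
the first factor commutes with all rotations, which gives a homomorphism
\[
\rho:G^1\to\pi_1(\Map(Y,\cM),\xi).
\]
Let $T=SO(2)\times SO(2)$, so that $BT\to Y$ is a mod $p$ homology
equivalence, and give $BT$ its usual cells of even dimension. The first step
is to show that $\rho$ is nontrivial on a skeleton whose dimension does not
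depend on $p$.

\begin{thm}\label{detect} (\S\ref{polygons})
If $\sigma\in G^1$ and $\rho(\sigma)$ restricts trivially to the
$(2m+4)$-skeleton of $BT$, then $\kappa(\sigma)=0$.
\end{thm}

The units $\eta_a$ enter because they are the ratios between diagonals and
sides of regular $p$-gons. The second step locates the first obstruction to
trivializing $\rho(\sigma)$. The two copies of $G$ act in the same way on
$\pi_*\Aut(\cE)$ but in different ways on $H^*Y$, and this leaves room for
only two degrees.

\begin{thm}\label{weights} (\S\ref{weightsection})
Suppose that $p$ does not divide the numerator of the Bernoulli number
$B_{m+1}$. Then for $b=0$ or for $b=1$, the group $\pi_{2m+4b}\Aut(\cE)$ has
a $g$-stable subquotient of order $p$ on which $g$ acts as multiplication by
$q^b$.
\end{thm}

These weights are too small to come from rational homotopy. The classes in
question are therefore torsion in each finite range of arities. Torsion
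classes for different primes can be chosen independently, and so they give
uncountably many elements of the integral homotopy groups.
\end{topic}

\begin{topic}{Some additional comments}
The idea of carrying Galois symmetries from $E_2$ to $E_d$ by additivity is
due to Boavida de Brito and Horel \cite{BH}, who combined it with the
Dwyer--Hess delooping to study long knots \cite{BHknots}. Krannich and Kupers
\cite{KKpw} use a tensor product of rational pro-operads, and the resulting
weights on automorphisms of truncated operads. Sections \ref{completed} and
\ref{truncations} adapt these ideas. The categories in \S\ref{links} are
built from the configuration categories of \cite{BW} \cite{BWprod}. The
possibility of homotopy classes which are limits of torsion classes is
raised in \cite[\S4]{Ku}. Our use of cyclotomic units is analogous to their
use in \cite{BHM}, although we need no $K$-theory.

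We do not decide which of the two groups in \ref{main} is the large one, and
we prove nothing about the injectivity of \eqref{approx} on homotopy groups.
\end{topic}

\begin{topic}{Notation and terminology}
The \emph{rank} of an abelian group $A$ is $\dim_\Q(A\otimes\Q)$. Cohomology
has coefficients in $\F_p$ unless others are shown, and $P^1$ is the first
Steenrod power. For a map $X\to B$ we write $H^*(B,X)$ for the reduced
cohomology of the cofibre of $X_+\to B_+$. A \emph{$p$-equivalence} is a mod
$p$ homology equivalence. The join is denoted by $*$, the classifying space
of a category by $|-|$, and the cyclic group of order $p$ by $C_p$.
\end{topic}

\begin{org}
Section \ref{completed} constructs the action on $\cE$. Section \ref{links}
attaches to an operad a pair of maps which record the sides and the
diagonals of a polygon, and \S\ref{polygons} compares these maps to prove
\ref{detect}. Section \ref{weightsection} deduces \ref{weights}. The last two
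sections return to integral coefficients and to manifolds.
\end{org}

\section{Completed operads and their symmetries}\label{completed}

In this section we recall the Galois action on the completion of $E_2$ and
use it to construct an action on $\cE$.

\begin{topic}{Profinite operads}
Let $\cV$ be the $\infty$-category of $p$-profinite spaces \cite[\S3]{DAG}.
It has all small limits, and there is a completion functor $X\mapsto\hat X$
from spaces to $\cV$ which is left adjoint to $\Map(*,-)$. Equivalences in
$\cV$ are detected by continuous mod $p$ cohomology, so completion preserves
finite products of spaces of finite type.

A \emph{profinite operad} is a functor $\cV^{\mathrm{op}}\to\Op$,
$K\mapsto R_K$, such that each $R_K$ is reduced and each functor
$K\mapsto R_K(n)$ is representable. For instance, there is a profinite operad
$\hat E_d$ whose operations of arity $n$ at $K$ are
$\Map(K,\widehat{E_d(n)})$. We regard ordinary operads as constant functors,
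so that there is a map $E_d\to\hat E_d$, and we form tensor products of
functors objectwise. The value of $\hat E_4$ at a point is $\cE$. We write
$\cP$ for the value of $\hat E_2$ at a point.
\end{topic}

\begin{topic}{The Galois action}\label{galois}
For a geometrically connected variety $X$ over a subfield of $\bar\Q$, let
$\Pi(X)$ be its geometric pro-$p$ fundamental groupoid. The spaces $E_2(n)$
are aspherical and the pure braid groups are good at $p$, so $\hat E_2$ is
given by the pro-$p$ completion of the operad of parenthesized braids. Thus
$\cP$ is this operad of groupoids with its topology forgotten. We use the
following theorem of Drinfeld and Ihara; see \cite[\S4]{Dr}, \cite{IM}, and,
for the operadic formulation, \cite{Fr} \cite{Ho} \cite{BH}.
\begin{quote}
The group $G$ acts on the completed operad of parenthesized braids. Its
groupoid of arity $I$ is $G$-equivariantly equivalent to
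$\Pi(\Conf_I(\mathbb A^1_\Q))$, naturally for injections of finite sets.
\end{quote}
The equivalence takes parenthesized words to rational tangential base points.

The full twists form an automorphism of the identity map of the operad of
parenthesized braids. The corresponding action of $B\Z$ is the action of
$SO(2)$ on $E_2$ by rotation. On the completion it extends to an action of
$B\Z_p$. A full twist is the image of the generator of $\pi_1\Gm$ under the
scaling action on configurations, so $\sigma\in G$ raises it to the power
$\chi(\sigma)$. Hence $\cG=B\Z_p\rtimes G$ acts on $\hat E_2$ and on $\cP$,
and $E_2\to\cP$ is $SO(2)$-equivariant.
\end{topic}

\begin{prop}\label{action}
There is an action of $\cG\times\cG$ on $\cE$, and an equivariant map
$\cP\otimes\cP\to\cE$, such that
\begin{enumerate}
\item the composite $E_4\simeq E_2\otimes E_2\to\cP\otimes\cP\to\cE$ is the
completion map, and
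\item for each $\sigma\in G$, the elements $(\sigma,1)$ and $(1,\sigma)$ have
the same image in $\pi_0\Aut(\cE)$.
\end{enumerate}
\end{prop}

By (2), conjugation gives an unambiguous action of $g$ on $\pi_*\Aut(\cE)$.
This is the action meant in \ref{weights}.

\begin{lem}\label{reflection}
For every profinite operad $R$, the maps
$E_2\otimes E_2\to\hat E_2\otimes\hat E_2$ and $E_4\to\hat E_4$ induce
equivalences on $\Map(-,R)$.
\end{lem}

\begin{proof}
Every operad is canonically the colimit of the free operads on trees which
map to it \cite{HM}. If $S$ is a tree and $O$ is reduced, then $\Map(S,O)$ is
a product of spaces $O(n)$, one for each vertex of $S$. So for any operad $Q$
the presheaf $K\mapsto\Map(Q,R_K)$ is a limit of representable presheaves,
and is itself representable.

Let $A$ and $B$ be functors $\cV^{\mathrm{op}}\to\Op$. Since $\otimes$
preserves colimits in each variable, $\Map(A\otimes B,R)$ is the space of
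maps of presheaves on $\cV$
\[
\Map(S,A)\times\Map(S',B)\to\Map(S\otimes S',R)
\]
which are natural in the trees $S$ and $S'$. For $A=B=E_2$ the source is
constant, with value a finite product $X$ of spaces $E_2(n)$. For
$A=B=\hat E_2$ it is represented by $\hat X$. These two presheaves have the
same maps into any representable presheaf. This proves the first assertion,
and the same argument with one tree proves the second.
\end{proof}

\begin{proof}[Proof of \ref{action}]
By \ref{reflection}, $\hat E_4$ is the initial profinite operad under
$\hat E_2\otimes\hat E_2$. Hence $\Aut(\hat E_2\otimes\hat E_2)$ acts on it,
and the map $\hat E_2\otimes\hat E_2\to\hat E_4$ is equivariant. Restricting
the action to $\cG\times\cG$ and evaluating at a point gives everything
except (2).

The automorphisms $(\sigma,1)$ and $(1,\sigma)$ are conjugate by the
interchange of the tensor factors. On $E_4$ this interchange is induced by
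exchanging the two summands of $\R^2\oplus\R^2$. That linear map lies in
$SO(4)$, so it acts on $E_4$, and therefore on $\hat E_4$, by a map homotopic
to the identity.
\end{proof}

\section{Links of diagonals}\label{links}

Let $I=\Z/p$, with $C_p$ acting by translation. For a real vector space $V$
and a nonzero $c\in I$, the formula
\begin{equation}\label{linear}
(v_i)_{i\in I}\mapsto(v_{i+c}-v_i)_{i\in I}
\end{equation}
defines an injective linear map $V^I/V\to V^I$. We show that the induced map
of spheres can be recovered from the little disc operad of $V$. For a reduced
operad $O$, let $\gamma_c:O(I)\to O(2)^I$ be the map whose $i$th coordinate
forgets all inputs except $i$ and $i+c$.

\begin{prop}\label{linkprop}
For every reduced operad $O$ there are commutative squares of $C_p$-spaces
\[
\begin{CD}
O(I)@>{\gamma_c}>>O(2)^I\\
@VVV @VVV\\
L(O)@>{\varphi_c}>>J(O)
\end{CD}
\]
which are natural in $O$, have vertical maps independent of $c$, and have the
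following properties.
\begin{enumerate}
\item The functors $L$ and $J$ take arity-wise $p$-equivalences to
$p$-equivalences.
\item For $O=E_d$ and $V=\R^d$, the maps $\varphi_c$ are
$SO(d)\times C_p$-equivariantly equivalent to the maps $S(V^I/V)\to S(V^I)$
induced by \eqref{linear}.
\item If $A$ and $B$ are reduced, a map $A\otimes B\to O$ naturally induces
maps
\begin{gather*}
L(A)*L(B)\to L(O),\qquad J(A)*J(B)\to J(O),\\
A(2)*B(2)\to O(2).
\end{gather*}
The first two commute with the maps $\varphi_c$. For
$E_2\otimes E_2\to E_4$ all three are equivalences.
\end{enumerate}
\end{prop}

\begin{proof}
For a finite set $X$, let $Z_O(X)$ be the following $\infty$-category. An
object is a finite set $N$ together with an operation $o\in O(N)$ and a map
$\alpha:X\to N$. A morphism $(N,o,\alpha)\to(N',o',\alpha')$ consists of a map
$f:N\to N'$ with $f\alpha=\alpha'$, operations $o_j\in O(f^{-1}j)$ for
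$j\in N'$, and a path from $o$ to the composite of $o'$ with the $o_j$. This
construction is contravariant in $X$. The category has a terminal object,
with $N$ a point, so its classifying space is contractible.

Let $Z'_O(X)$ be the full subcategory on which $\alpha$ is not constant. It
is a sieve: an object which maps to $Z'_O(X)$ belongs to it. Put
$L(O)=|Z'_O(I)|$. Let $J(O)$ be the classifying space of the sieve in
$Z_O(\{0,1\})^I$ on which at least one coordinate lies in $Z'_O(\{0,1\})$. A
function on $I$ is constant if it agrees at $i$ and $i+c$ for every $i$, so
restriction to these pairs defines $\varphi_c$.

Consider the subcategory of $Z_O(X)$ on which $\alpha$ is injective. It
contains $O(X)$ as the part where $\alpha$ is bijective, and this inclusion
has a right adjoint, which forgets the inputs outside the image of $\alpha$.
So its classifying space is $O(X)$, naturally for injections. Taking $X=I$
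and $X=\{0,1\}$ gives the square, and shows that
$|Z'_O(\{0,1\})|\simeq O(2)$. The nerve of a union of sieves is the union of
their nerves. It follows that $J(O)$ is the join of $p$ copies of $O(2)$.

The space $L(O)$ is the realization of a simplicial space which in degree $n$
is a disjoint union, over chains $I\to N_0\to\dots\to N_n$ with nonconstant
composite, of finite products of spaces of operations. This gives (1).

For $O=E_d$ we may, without changing the homotopy type, equip each object of
$Z_O(X)$ with points $v_i$, $i\in X$, where $v_i$ lies in the little disc
numbered $\alpha(i)$. Morphisms are required to preserve these points.
Recording them gives a map $|Z_O(X)|\to V^X$ which is $SO(d)$-equivariant,
natural in $X$, and carries $|Z'_O(X)|$ to the complement $V^X\setminus V$ of
the diagonal. We claim that this last map is an equivalence. By forgetting
inputs as above, we may pass to the subcategory on which $\alpha$ is
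surjective. The category $Z_O(\emptyset)$ is the configuration category of
$V$. In its particle model \cite[\S3, \S7]{BW} our subcategory becomes the
opposite of the exit path category of $V^X\setminus V$, stratified by the
partial diagonals. The classifying space of an exit path category is the
underlying space \cite[A.9]{HA}, which proves the claim. Dividing by
translations gives (2).

A map $A\otimes B\to O$ is a bifunctor of operads. It induces functors
$Z_A(X)\times Z_B(X)\to Z_O(X)$, natural in $X$, which take the product of
the two sets $N$ and pair the two maps $\alpha$. The preimage of $Z'_O$ is
$(Z'_A\times Z_B)\cup(Z_A\times Z'_B)$, whose classifying space is
$|Z'_A|*|Z'_B|$. The same holds for the sieves defining $J$. This gives the
maps in (3). For the product of little cubes, the identification of the
previous paragraph, made with cubes instead of discs, turns each of them into
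a standard equivalence $S(W)*S(W')\to S(W\oplus W')$.
\end{proof}

\section{Regular polygons and the proof of \ref{detect}}\label{polygons}

By \ref{linkprop}, $L(\cE)$ and $J(\cE)$ have the mod $p$ homology of
$S^{4p-5}$ and $S^{4p-1}$. Fix $\sigma\in G^1$. In proving \ref{detect} we
may replace $\sigma$ by $\sigma^{p-1}$, and so we assume that $(\sigma,1)$
acts trivially on these homology groups. Write $k_a$ for $k_a(\sigma)$.

The group $\Z\times T\times C_p$ acts on $L(\cE)$ and $J(\cE)$, with the
generator of $\Z$ acting as $(\sigma,1)$. Let $L_B$ and $J_B$ be the homotopy
orbit spaces. They fibre over
\[
B=S^1\times BT\times BC_p,\qquad
H^*B=\F_p[x,y,u]\otimes\Lambda[t,\epsilon].
\]
Here $t\in H^1S^1$, the classes $x,y\in H^2BT$ belong to the two factors of
$T$, and $\epsilon,u$ are the generators of $H^*BC_p$ in degrees $1$ and $2$.

Let $M_B$ be the homotopy coequalizer of
$\varphi_1,\varphi_q:L_B\to J_B$. It maps to the homotopy coequalizer of two
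copies of the identity of $B$, which is $S^1\times B$. Let $s$ generate the
first cohomology of this new circle. We study the $H^*B$-module
\[
H=H^*(S^1\times B,\,M_B).
\]
Since $P^1\epsilon=0$, the operation $P^1$ acts on $H/\epsilon H$. Put
\[
z_a=x+au,\qquad w=\prod_{a=1}^{p-1}(y+au),\qquad
e_L=w\prod_{a=1}^{p-1}z_a,\qquad e_J=xy\,e_L.
\]
We need two lemmas.

\begin{lem}\label{free}
The module $H$ is free on classes $U'$ and $U$ of degrees $4p-3$ and $4p$,
and this remains so after restriction to a subspace of $B$. Modulo
$\epsilon$, the map $H\to H^*(S^1\times B)$ is injective and has the form
\[
U'\mapsto s\,e_L,\qquad U\mapsto e_J+stF
\]
for some $F\in\F_p[x,y,u]$.
\end{lem}

\begin{lem}\label{divisible}
With suitable signs for $s$ and $u$, the image of $H$ in $H^*(S^1\times B)$
lies in the ideal generated by $(z_a+k_ast)w$, for each $a$ with
$1\le a\le p-1$.
\end{lem}

\begin{proof}[Proof of \ref{detect}]
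We calculate modulo $\epsilon$. By \ref{divisible}, for each $a$ there are
polynomials $A,A'$ such that
\[
e_J+stF=(z_a+k_ast)\,w\,(A+stA').
\]
Thus $F=k_ae_J/z_a+z_awA'$. It follows that $F-\sum_ak_ae_J/z_a$ is divisible
by every $z_aw$, and hence by $e_L$. After changing $U$ by a multiple of
$tU'$ we may assume that
\[
F=\sum_ak_a\,e_J/z_a .
\]
Since $e_L$ and $e_J$ are products of linear forms, we have
$P^1e_L=\lambda_Le_L$ and $P^1e_J=\lambda_Je_J$ for polynomials which satisfy
$\lambda_J-\lambda_L=x^{p-1}+y^{p-1}$. Moreover
$P^1(e_J/z_a)=(\lambda_J-z_a^{p-1})e_J/z_a$. The injectivity in \ref{free}
now gives
\begin{equation}\label{steenrod}
P^1U'=\lambda_LU',\qquad
P^1U=\lambda_JU+t\,xy\sum_ak_az_a^{p-2}\,U'.
\end{equation}

Let $K$ be the $(2m+4)$-skeleton of $BT$, and restrict to
$S^1\times K\times BC_p\subset B$. If $\rho(\sigma)$ is trivial on $K$, the
family of operads over $S^1\times K$ is pulled back from $K$. All of our
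constructions are natural in the operad, so the restricted module has the
form $\Lambda[t]\otimes H_0$, with $P^1$ acting on $H_0$. For reasons of
degree, $U'\in H_0$ and $U=U_0+tfU'$, where $U_0\in H_0$ and $f$ is a linear
form in $x,y,u$. Comparing the coefficients of $t$ in \eqref{steenrod} gives
\[
xy\sum_ak_a(x+au)^{p-2}=f^p-(x^{p-1}+y^{p-1})f
\]
in $\F_p[x,y,u]/(x,y)^{m+3}$. The monomial $x^{m+1}yu^{p-2-m}$ is nonzero in
this ring. It does not occur on the right, and on the left its coefficient is
$\binom{p-2}{m}\kappa(\sigma)$. Hence $\kappa(\sigma)=0$.
\end{proof}

\begin{proof}[Proof of \ref{free}]
By the Serre spectral sequence, $H^*(B,L_B)$ and $H^*(B,J_B)$ are free over
$H^*B$ on Thom classes $U_L$ and $U_J$. Call their images in $H^*B$ the Euler
classes. Modulo $\epsilon$, a class of even degree is determined by its
restriction to $BT\times BC_p$. By \ref{action}(1) and \ref{linkprop}, there
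are $T\times C_p$-equivariant $p$-equivalences
\[
S(\C^I/\C)*S(\C^I/\C)\to L(\cE),\qquad S(\C^I)*S(\C^I)\to J(\cE).
\]
We can therefore normalize the Thom classes so that the Euler classes are
$e_L$ and $e_J$ modulo $\epsilon$. In particular the Euler classes are not
zero divisors, and both relative cohomology groups inject into $H^*B$.

The maps $\varphi_1^*$ and $\varphi_q^*$ are compatible with these
injections, so they agree on $U_J$. The long exact sequence of the
coequalizer thus reduces to
\[
0\to H^{*-1}(B,L_B)\to H\to H^*(B,J_B)\to0,
\]
and the same holds over any subspace of $B$. Let $U'$ be the image of $U_L$,
up to sign, and let $U$ be a lift of $U_J$. The sequence maps to
$0\to sH^*B\to H^*(S^1\times B)\to H^*B\to0$, and this gives the formulas.
They imply the injectivity modulo $\epsilon$, since $e_L$ and $e_J$ are not
zero divisors.
\end{proof}

\begin{proof}[Proof of \ref{divisible}]
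We construct an oriented fibration $M_a\to S^1\times B$ whose fibre is a mod
$p$ homology sphere, whose Euler class is $(z_a+k_ast)w$, and which maps to
$M_B$ over $S^1\times B$. The image of $H$ then vanishes on $M_a$, and the
lemma follows from the Gysin sequence.

Work over the field $\Q(\mu_{p^\infty})$, and consider the family of regular
polygons
\[
\iota_a:\Gm\to\Conf_I(\mathbb A^1),\qquad v\mapsto(v\zeta^{ai})_{i\in I}.
\]
The vertices are distinct because $p$ is prime. This map commutes with
scaling, and it is $C_p$-equivariant if the generator acts on $\Gm$ as
multiplication by $\zeta^a$. Taking the difference of two points identifies
$\Pi(\Conf_2(\mathbb A^1))$ with $\Pi(\Gm)$. By \ref{galois}, the map
$\gamma_c$ for $\cP$ is therefore induced by the morphism
$\Conf_I(\mathbb A^1)\to\Gm^I$ given by \eqref{linear}. For these morphisms
\[
\gamma_q\iota_a(v)=\bigl(v(\zeta^{aq}-1)\zeta^{ai}\bigr)_i
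=\gamma_1\iota_a(\eta_av).
\]
Let $X_a\simeq B\Z_p$ be the classifying space of $\Pi(\Gm)$ with its
topology forgotten. The maps $\iota_a$ and $\gamma_1\iota_a$, followed by the
vertical maps of \ref{linkprop}, give a map of parallel pairs
\begin{equation}\label{first}
(1,\eta_a:X_a\rightrightarrows X_a)\longrightarrow
(\varphi_1,\varphi_q:L(\cP)\rightrightarrows J(\cP)).
\end{equation}
It is equivariant for $\sigma$, for rotations, and for $C_p$.

Let the second factor of $T$ act trivially on \eqref{first}. Taking homotopy
orbits and the coequalizer of the left hand pair gives a principal
$B\Z_p$-fibration over $S^1\times B$. Since $H^1(BT\times BC_p;\Z_p)=0$, its
class in $H^2(S^1\times B;\Z_p)$ is the sum of its restrictions to $BT$, to
$BC_p$ and to $S^1\times S^1$. Modulo $p$ the first two are $x$ and $au$, with
a choice of sign for $u$. The third is the class of a central extension of
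$\Z^2$ by $\Z_p$, and so it is the commutator of lifts of $\sigma$ and of
multiplication by $\eta_a$ to the tower of covers $v\mapsto v^{p^n}$ of
$\Gm$. A lift of the multiplication is a compatible choice of $p^n$th roots
of $\eta_a$. The commutator is thus the Kummer cocycle of $\eta_a$ evaluated
at $\sigma$, up to a sign which is independent of $a$ and which we absorb
into $s$. The Euler class of this fibration is therefore $z_a+k_ast$.

For the second tensor factor we use \ref{linkprop}(2). The two linear maps
$\C^I/\C\to\C^I$ are isomorphisms onto the subspace $W$ of vectors with sum
zero. So there is a map of parallel pairs
\begin{equation}\label{second}
(S(\C^I/\C)\rightrightarrows S(W))\longrightarrow
(L(E_2)\rightrightarrows J(E_2)),
\end{equation}
equivariant for $C_p$ and the second factor of $T$. The left hand pair gives
the sphere bundle of a complex vector bundle over $S^1\times B$. The two
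isomorphisms differ by a nonzero complex scalar on each eigenline of $C_p$,
so they are equivariantly isotopic, and the Euler class is $w$.

Now take the join of \eqref{first} and \eqref{second}, and apply
\ref{linkprop}(3) to the equivariant map
$\cP\otimes E_2\to\cP\otimes\cP\to\cE$. Passing to homotopy orbits and
coequalizers gives a map $M_a\to M_B$, where $M_a$ is the fibrewise join of
the two fibrations just described. Its Euler class is the product of theirs.
\end{proof}

\section{Weights and the proof of \ref{weights}}\label{weightsection}

In this section $p$ does not divide the numerator of $B_{m+1}$. The
arithmetic we need goes back to Kummer.

\begin{lem}\label{kummer}
The homomorphism $\kappa$ is nonzero, and
$\kappa(g\sigma g^{-1})=q^{-m}\kappa(\sigma)$ for all $\sigma\in G^1$.
\end{lem}

\begin{proof}
Put $i=m+1$, so that $i$ is even and $2\le i\le p-3$. Then $\kappa$ is the
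Kummer character of $\eta=\prod_a\eta_a^{a^{p-1-i}}$. Since
$g\eta_a=\eta_{qa}$, we have $g\eta\equiv\eta^{q^i}$ modulo $p$th powers. The
equivariance of the Kummer pairing gives
$q^i\kappa(g\sigma g^{-1})=q\kappa(\sigma)$, which is the second assertion.

If $\kappa=0$, then $\eta$ is a $p$th power in $\Q(\mu_{p^\infty})$. By
Kummer theory it is then a power of $\zeta$ times the $p$th power of a unit
of $\Z[\zeta]$. Consider Kummer's logarithmic derivative
\[
\delta_i:\Z_p[\zeta]^\times\to\Z/p,\qquad
f(\zeta)\mapsto\frac{d^i}{dv^i}\log f(e^v)\Big|_{v=0},
\]
where $f$ is a polynomial over $\Z_p$ (cf.\ \cite[\S8.3, \S13.7]{Was}). This
homomorphism vanishes on $\zeta$ and on $p$th powers. But
$\delta_i(\eta_a)=a^i(q^i-1)B_i/i$, and so
$\delta_i(\eta)=-(q^i-1)B_i/i\ne0$.
\end{proof}

\begin{proof}[Proof of \ref{weights}]
The group $G\times G$ acts on $Y$ by deck transformations, and $\xi$ is a
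homotopy fixed point for the induced action on $\Map(Y,\cM)$. So $G\times G$
acts on the target of $\rho$. Evaluation at a point identifies
$\pi_1\Map(Y,B\cG\times B\cG)$, based at the covering map, with
$G^1\times G^1$, and $G\times G$ acts on this group by conjugation. By
naturality $\rho$ is equivariant, if $g_1=(g,1)$ acts on $G^1$ by conjugation
and $g_2=(1,g)$ acts trivially.

Let $N_n\subset G^1$ be the kernel of the composite of $\rho$ with the map to
$\pi_1\Map(Y,\tau_{\le n}\cM)$, where $\tau_{\le n}$ is Postnikov truncation.
Write $\pi_n$ for $\pi_n\Aut(\cE)=\pi_{n+1}\cM$. For $n\ge1$, the fibre of
\[
\Map(Y,\tau_{\le n+1}\cM)\to\Map(Y,\tau_{\le n}\cM)
\]
has fundamental group $H^n(Y;\pi_n)$. Hence $N_n/N_{n+1}$ is a subquotient of
$H^n(Y;\pi_n)$, compatibly with $g_1$ and $g_2$.

The group $N_1$ is the kernel of $G^1\to\pi_0\Aut(\cE)$. By \ref{action}(2)
the image of $G$ in $\pi_0\Aut(\cE)$ is abelian, so $N_1$ contains the
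elements $g\sigma g^{-1}\sigma^{-1}$. By \ref{kummer}, $\kappa$ takes the
value $(q^{-m}-1)\kappa(\sigma)$ on such an element, and so it is nonzero on
$N_1$. On the other hand, obstruction theory shows that $\rho(\sigma)$ is
trivial on the $(2m+4)$-skeleton of $BT$ if $\sigma\in N_{2m+5}$. So $\kappa$
vanishes on $N_{2m+5}$, by \ref{detect}.

Choose $n$ with $1\le n\le2m+4$ such that $\kappa$ is nonzero on $N_n$ and
zero on $N_{n+1}$. Then $H^n(Y;\pi_n)$ has a subquotient $\Z/p$ on which
$g_1$ acts as $q^{-m}$ and $g_2$ acts trivially. Since $Y$ is simply
connected, $n\ge2$. The group $\pi_n$ is then a pro-$p$ group (see
\eqref{limit} below), so
\[
H^n(Y;\pi_n)\cong H^n(BT;\pi_n)=\bigoplus_{2(a+b)=n}x^ay^b\otimes\pi_n .
\]
On the summand $x^ay^b\otimes\pi_n$ the element $g_1$ acts as $q^{-a}g$ and
$g_2$ acts as $q^{-b}g$. Our subquotient is simple, so it is a subquotient of
one summand. On the corresponding subquotient of $\pi_n$, the element $g$
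acts both as $q^{a-m}$ and as $q^b$. Thus $a-b\equiv m$ modulo $p-1$. Since
$a+b\le m+2$ and $p-1>2m+2$, we get $a=b+m$. Therefore $b\le1$ and $n=2m+4b$.
\end{proof}

\section{Truncations and the proof of \ref{operadic}}\label{truncations}

For a reduced operad $O$, let $X_r(O)$ be the space of maps $E_4\to O$ which
are defined only in arities $1,\dots,r$. Discarding arity zero does not
change $\Map(E_4,O)$ \cite{HKK}, so
\[
\Map(E_4,O)\simeq\holim_rX_r(O).
\]
We take for $O$ the operad $E_4$, its completion $\cE$, or its
rationalization $E_4^\Q$, and base these spaces at the evident map. In each
case the base component of $\Map(E_4,O)$ is that of $\Aut(O)$, and $X_r(O)$ is
the space of endomorphisms of the truncation of $O$. In particular $g$ acts on
the tower $X_r(\cE)$ by conjugation.

In positive arities the Fulton--MacPherson operad is a cofibrant model of
$E_4$ \cite{Sa}. Its space of arity $r\ge2$ is a compact manifold of dimension
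$4r-5$ with a free action of $\Sigma_r$, and the boundary consists of the
decomposable operations. So $X_r(O)$ is built by finitely many fibrations
whose fibres are of the form $\Omega^jO(r')$.

Fix $n\ge2$ and put $A_r=\pi_nX_r(E_4)$. The spaces $E_4(r')$ are simply
connected and of finite type. By induction and the five lemma, $A_r$ is
finitely generated, $\pi_nX_r(\cE)=A_r\otimes\Z_p$, and
$\pi_nX_r(E_4^\Q)=A_r\otimes\Q$. Since $\lim^1$ vanishes on towers of compact
groups,
\begin{equation}\label{limit}
\pi_n\Aut(\cE)\cong\lim_r\,(A_r\otimes\Z_p).
\end{equation}
Let $A_r\tor$ be the torsion subgroup of $A_r$, and put
$\Theta_n=\lim_rA_r\tor$. This is a profinite abelian group, and so it is the
product of its primary parts.

\begin{prop}\label{bound}
There is an integer $W$, depending only on $n$, with the following property.
If the $p$-primary part of $\Theta_n$ is zero, then $\pi_n\Aut(\cE)$ is
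annihilated by a product of operators $g-q^\nu$, where the $\nu$ are integers
with $(n-1)/2\le\nu\le W$.
\end{prop}

\begin{proof}[Proof of \ref{operadic} (given \ref{bound})]
Since $m+1$ is even, $B_{m+1}\ne0$. By \ref{weights} there is a $b\in\{0,1\}$
such that, for $n=2m+4b$ and infinitely many $p$, the group $\pi_n\Aut(\cE)$
has a subquotient $\Z/p$ on which $g$ acts as $q^b$. Note that $b<(n-1)/2$. If
$p>W+1$, all of the operators in \ref{bound} are invertible on this
subquotient. Hence the $p$-primary part of $\Theta_n$ is nonzero for an
infinite set of primes.

It follows that $\Theta_n$ maps onto the product of the groups $\Z/p$ over
this set. That product is uncountable and has countable torsion, so it has
uncountable rank. Finally, $\Theta_n$ is a subgroup of $\lim_rA_r$, which is
a quotient of $\pi_n\Aut(E_4)$ by the Milnor sequence.
\end{proof}

\begin{lem}\label{eigen}
The eigenvalues of $g$ on $A_r\otimes\Q_p$ are of the form $q^\nu$, where
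$\nu$ is an integer with $(n-1)/2\le\nu\le n+2r$.
\end{lem}

\begin{proof}
The map $E_2(2)\to\cP(2)\simeq B\Z_p$ is a $p$-equivalence. By
\ref{linkprop}(3), so is the equivariant map $\cP(2)*\cP(2)\to\cE(2)$.
Therefore $g$ has degree $q$ on the $p$-complete $3$-sphere $\cE(2)$.

The cohomology ring of $E_4(r)$ is generated by classes pulled back from
$E_4(2)$, and its rational homotopy is generated under Whitehead products by
$\pi_3$. Both facts follow from the Fadell--Neuwirth fibrations. So pullback
along $g$ is multiplication by $q^c$ on $H^{3c}(\cE(r);\Z_p)$, and $g$ acts as
$q^\ell$ on $\pi_{2\ell+1}\cE(r)\otimes\Q$. There is no cohomology or rational
homotopy in other degrees.

Let $\partial\cE(r)$ be the derived space of decomposable operations. It is
the homotopy colimit, over a finite poset of trees, of products of spaces
$\cE(r')$ with $r'<r$. The pair $(\cE(r),\partial\cE(r))$ is $p$-equivalent to
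the Fulton--MacPherson manifold and its boundary. The spectral sequence of
the homotopy colimit and the exact sequence of the pair show that the
eigenvalues of pullback along $g$ on
$H^j(\cE(r),\partial\cE(r);\Z_p)\otimes\Q$ are of the form $q^c$ with
$0\le3c\le j$.

The fibre of $X_r(\cE)\to X_{r-1}(\cE)$ is the space of
$\Sigma_r$-equivariant self-maps of $\cE(r)$ under $\partial\cE(r)$. The
Postnikov tower of the target gives $\pi_n$ of this fibre a finite
$g$-stable filtration. Its quotients are subquotients of the Borel cohomology
groups
\[
H^j_{\Sigma_r}\bigl(\cE(r),\partial\cE(r);\,\pi_{n+j}\cE(r)\bigr),\qquad
0\le j\le4r-5 .
\]
Rationally, conjugation by $g$ acts on these with eigenvalues $q^\nu$, where
$\nu=\ell-c$, $2\ell+1=n+j$ and $0\le3c\le j$. Thus
$n\le2\ell+1-3c\le2\nu+1$ and $\nu\le\ell\le n+2r$. The lemma follows by
induction on $r$.
\end{proof}

\begin{proof}[Proof of \ref{bound}]
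By \cite[Theorem 1]{FW}, $\pi_n\Aut(E_4^\Q)$ is the homology in degree $n$ of
Kontsevich's graph complex $\mathsf{GC}^2_4$. Apart from at most one polygon
in each degree, this homology comes from connected graphs whose vertices are
at least trivalent \cite{Wi}. Such a graph with $h$ loops and $v$ vertices has
degree $3h-v+1\ge h+3$. So $\pi_n\Aut(E_4^\Q)$ is finite-dimensional, and so is
its quotient $\lim_r(A_r\otimes\Q)$.

A tower of finite-dimensional vector spaces with finite-dimensional limit is
pro-constant. Hence there is an $r_0$, independent of $p$, such that
$\lim_r(A_r\otimes\Q_p)$ injects into $A_{r_0}\otimes\Q_p$. By \eqref{limit},
the kernel of
\[
\pi_n\Aut(\cE)\to\lim_r\,(A_r\otimes\Q_p)
\]
is the $p$-primary part of $\Theta_n$. If this is zero, then $\pi_n\Aut(\cE)$
embeds equivariantly in $A_{r_0}\otimes\Q_p$, and it is annihilated by the
characteristic polynomial of $g$ on that space. By \ref{eigen} we may take
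$W=n+2r_0$.
\end{proof}

\section{The main theorem}\label{final}

\begin{proof}[Proof of \ref{main}]
For $n\ge6$, the sequence \eqref{deloop} gives an exact sequence of abelian
groups
\[
\pi_nO(4)\to\pi_n\Aut(E_4)\to\pi_{n-5}T_\infty\Diff_\partial(D^4).
\]
The first group is finite. Applying \ref{operadic} with $m=2k+3$ gives the
assertion about ranks for $M=D^4$.

If $M\subset\R^4$, choose concentric round discs with $D$ in the interior of
$M$ and $M$ in the interior of $D'$. Extension by the identity \cite{KKdisc}
gives maps
\[
T_\infty\Diff_\partial(D)\to T_\infty\Diff_\partial(M)\to
T_\infty\Diff_\partial(D').
\]
Their composite attaches a collar, and so it is an equivalence. The first map
is therefore injective on homotopy groups.

For $M=S^4$, isotopy extension in embedding calculus \cite[\S6]{KnK}
identifies $T_\infty\Diff_\partial(D^4)$, on identity components, with the
fibre of restriction from $T_\infty\Diff(S^4)$ to the space of embeddings of
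a disc in $S^4$. This last space is equivalent to $O(5)$, whose homotopy
groups are countable. So the assertion about ranks holds here too.

Finally, $\Diff_\partial(M)$ is a separable metrizable Fr\'echet manifold up
to homotopy, and so its homotopy groups are countable. The map \eqref{approx}
thus has a cokernel of uncountable rank on infinitely many homotopy groups.
\end{proof}

\end{document}
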